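\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Mixing of the matrix walk on a grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk on $\SL_n(q)$ in which the rows sit at the vertices of a $d$-dimensional grid and each step multiplies two neighbouring rows by a uniform element of $\SL_2(q)$. For $q=2$ this is a random nearest neighbour CNOT circuit. For every $d\ge2$ and every prime $q$ we prove that the total variation mixing time is of order $n^2$, matching the counting bound. As a consequence, the expected complexity of the circuit grows linearly until it saturates. The proof is a multiscale entropy argument driven by the biased voter model.
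\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $q$ and an integer $d\ge2$. Let $\Lambda=\{1,\dots,L\}^d$ be the grid with $n=L^d$ vertices, and let $G=\SL_n(q)$ be the group of determinant one matrices over $\F_q$ with rows and columns indexed by $\Lambda$. A \emph{gate} on an edge $\{i,j\}$ is an element of the copy of $\SL_2(q)$ acting on the coordinates $i$ and $j$. A step of the \emph{matrix walk on $\Lambda$} picks a uniform edge and multiplies the current matrix on the left by a uniform gate on that edge. The uniform distribution on $G$ is stationary, and we determine the order of the time needed to reach it.

\begin{maintheorem}\label{t:main}
There are constants $c,C>0$, depending only on $d$ and $q$, such that the lazy matrix walk on $\Lambda$ satisfies $cn^2\le\tmix\le Cn^2$.
\end{maintheorem}

The lower bound comes from counting circuits. The upper bound says that, up to a constant factor, a random local circuit produces a uniform matrix with as few gates as an optimally designed local circuit needs for a typical one.

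\subsection{Background}

Row operations along a path, in one direction only, give the upper triangular matrix walk. Stong~\cite{Stong} found the order of its spectral gap, Coppersmith and Pak~\cite{CP} proved $O(n^2)$ mixing over large fields, and Peres and Sly~\cite{PS} proved it for fixed $q$. See~\cite{GM,NS} for later developments.

Row operations between arbitrary pairs of rows give the transvection walk of Diaconis and Saloff-Coste~\cite{DS}. Its spectral gap follows from work of Kassabov~\cite{K1}. Ben-Hamou~\cite{BH} showed that over $\F_2$ it mixes in $O(n^2\log n)$ steps; see also~\cite{BHO,PiS}. Braverman, Jain and Newman~\cite{BJN} obtained the order $n^2$ when $q\ge(5000n)^{6n^2}$.

For walks which are both local and unrestricted in direction, the results we know of concern spectral gaps, such as the optimal gap for Clifford circuits due to Baer and Haah~\cite{BaH}. On the grid an optimal gap gives only $\tmix=O(n^3)$. Moreover, no bound on the $\ell^2$ distance, and so no direct use of a logarithmic Sobolev inequality, can give Theorem~\ref{t:main}. With probability at least $e^{-Ct/L}$ none of the first $t$ steps crosses the middle of the grid, and the walk then lies in a subgroup of index $q^{cn^2}$. The $\ell^2$ mixing time is therefore at least of order $n^{2+1/d}$.

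Theorem~\ref{t:main} also shows that random circuits cannot be compressed by more than a constant factor. Let $\ell(g)$ be the least number of gates with product $g$.

\begin{maintheorem}\label{t:complexity}
There is $c=c(d,q)>0$ such that, if $g_t$ is the position of the lazy walk after $t$ steps from the identity, then $\E\,\ell(g_t)\ge c\min(t,n^2)$.
\end{maintheorem}

For comparison, summing ranks across hyperplanes cannot certify a complexity beyond order $n^{1+1/d}$. For linear growth of complexity in other random circuit models, at rates which lose powers of $n$, see~\cite{CHH}.

The argument of~\cite{PS} treats one column at a time, using steps which the earlier columns do not see. In our walk every gate acts on every column, and we proceed in two stages. First we show that each step produces a constant amount of entropy, on average, as long as $\gamma n^2$ of it is missing. If the law is far from invariant under the group of a box, then it is far from invariant under most scrambled copies of the group of a smaller box. The last part of the circuit does the scrambling, and in this way the lack of invariance passes down to boxes of bounded size. Second, we show that a bounded number of factors, each missing only $\gamma n^2$ of entropy, multiply to a nearly uniform element.

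The second stage is close in spirit to the mixing theorem of Evra, Kindler and Lifshitz~\cite{EKL} for global sets, though we use Heisenberg subgroups in place of hypercontractivity. It borrows the rank of a representation from Gurevich and Howe~\cite{GH}, block elementary generation from Kassabov~\cite{K2}, and the density restoring partition from communication complexity~\cite{GPW}. The column decomposition of~\cite{PS} reappears in Proposition~\ref{p:gain}, and their theorem supplies the spectral gap.

The hypothesis $d\ge2$ enters once: a circuit at scale $r$ has about $r^{d+1}$ gates, which must be negligible next to $r^{2d}$. We do not treat the path, and we do not prove cutoff.

\subsection{The biased voter model}

The role of the East model in~\cite{PS} is taken here by the biased voter model~\cite{BG}, a Markov chain on subsets $A\subset\Lambda$. When an edge with exactly one endpoint in $A$ is chosen, both endpoints join $A$ with probability $\frac q{q+1}$ and both leave it with probability $\frac1{q+1}$. Other edges have no effect.

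A uniform gate maps a uniform element of $\F_q\times\{0\}$ to $0$ with probability $1/q$, and otherwise to a uniform nonzero vector. This is the mixture of the uniform law on $\F_q^2$ and the point mass at $0$, with weights $\frac q{q+1}$ and $\frac1{q+1}$. So a uniform vector supported on $A$ evolves into a uniform vector supported on a random set, and that set follows the biased voter model. This is a form of the domain wall description of random circuits~\cite{NVH}.

\section{Preliminaries}

Logarithms and entropies are in base $q$, and $n$ is large. Constants $c,C$ depend only on $d$ and $q$ unless stated otherwise.

We work in continuous time. Every edge carries a rate one Poisson clock, and a uniform gate is applied at each ring. Let $X_t$ be this walk started from $I$ and let $\mu_t$ be its law. Note that $X_t^{-1}$ also has law $\mu_t$. The mixing time is the first time at which the total variation distance to the uniform law is below $1/(2e)$. By Theorem~20.3 of~\cite{LPW}, the upper bound of Theorem~\ref{t:main} follows if, for each $\epsilon>0$, the law $\mu_t$ is within $\epsilon$ of uniform at some time $t\le C(\epsilon)n$.

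Let $V=\F_q^\Lambda$ and let $V^*$ be the space of row vectors. For $B\subset\Lambda$ write $V_B$ and $V_B^*$ for the vectors supported on $B$, and $G_B=\SL(V_B)\le G$. If $P\subset V$ and $Q\subset V^*$ are subspaces with $Q(P)=0$, let
\[
N(P,Q)=I+P\otimes Q,
\]
an abelian subgroup of $G$. A \emph{block} is a pair of subspaces $W\subset V$, $W^*\subset V^*$ in perfect duality, and its group is $\SL(W)=G\cap(I+W\otimes W^*)$. Two subspaces whose pairing has rank $r$ contain blocks of every dimension up to $r$. We call $(P,U,Q)$ a \emph{Heisenberg triple} if $(U,U^*)$ is a block and $Q(P)=Q(U)=U^*(P)=0$. Then $N(P,U^*)$ and $N(U,Q)$ generate a group of $3\times3$ block unitriangular matrices, with corner $N(P,Q)$.

For a unitary representation $\rho$ and a complex measure $\theta$ write $\rho(\theta)=\sum_g\theta(g)\rho(g)$. Norms of operators are operator norms.

\begin{proposition}\label{p:gap}
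There is $\lambda>0$, independent of $n$, such that $\|\rho(\mu_t)\|\le e^{-\lambda t}$ for every nontrivial irreducible representation $\rho$ of $G$.
\end{proposition}

\begin{proof}
Let $\Pi_H$ project onto the $H$-invariant vectors. The Dirichlet form of the walk is $\mathcal E(v)=\sum_e\|v-\Pi_{G_e}v\|^2$. Number the vertices along a Hamiltonian path, and let $\mathcal U^\pm$ be the upper and lower unitriangular groups. By Propositions~3.1 and~3.2 of~\cite{PS}, the continuous time upper triangular walk converges at an exponential rate independent of $n$, so its spectral gap is bounded below. Its elementary subgroups lie in the groups $G_e$, so $\|v-\Pi_{\mathcal U^\pm}v\|^2\le C\mathcal E(v)$. Since $G=\mathcal U^+\mathcal U^-\mathcal U^+\mathcal U^-$ by~\cite{VSS}, we get $\|\rho(g)v-v\|^2\le C\mathcal E(v)$ for all $g$. Averaging over $g$ gives $\|v\|^2\le C\mathcal E(v)$.
\end{proof}

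Put $t_0=\lambda^{-1}n\ln q$. Applying the proposition to the action on nonzero vectors gives $\P(X_{t_0}v=w)\le3q^{-n}$ for $v,w\ne0$. Hence, for subspaces $P,P'$ of dimension at most $n/100$,
\begin{equation}\label{e:generic}
\P(X_{t_0}P\cap P'\ne0)\le 3q^{-n/2},
\end{equation}
and the same holds in $V^*$.

\subsection{The continuous time biased voter model}

Fix $x\in\Lambda$ and let $B(r)=\{y\in\Lambda:|y-x|_\infty\le r\}$. For $1\le r\le L$ we have $r^d\le|B(r)|\le(3r)^d$. Let $A_t$ be the biased voter model with rate one clocks.

\begin{proposition}\label{p:voter}
There are $c_1,C_1>0$, depending only on $d$, with the following property. Let $r\ge10$, $\kappa\ge3$ and $\kappa r\le L$. If $A_0=B(r)$ and $\tau=C_1\kappa r\ln\kappa$, then
\[
\P\big(|B(\kappa r)\setminus A_\tau|>|B(r)|\big)\le C_1(\ln\kappa)\,e^{-c_1|B(r)|}.
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $d$. Let $m=|B(r)|$ and $w(y)=\exp(-|y-x|_1/\kappa r)$, and put $\Phi_t=w(A_t)$ and $W=w(\Lambda)$. Let $\partial(A)$ be the sum of $w(j)$ over edges $\{i,j\}$ with $i\in A$, $j\notin A$. Adjacent weights differ by a factor at most $e^{1/10}$, so
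\[
\tfrac q{q+1}\big(e^{-w(j)/10}-1\big)+\tfrac1{q+1}\big(e^{w(i)/10}-1\big)\le-\tfrac1{50}w(j).
\]
Thus $\exp\big(-\frac1{10}\Phi_t+\frac1{50}\int_0^t\partial(A_s)\,ds\big)$ is a supermartingale. In particular, after any stopping time, $\Phi$ ever falls by $h$ with probability at most $e^{-h/10}$.

In one dimension, the total weight beyond an edge, as seen from $x$, is at most $C\kappa r$ times the weight at that edge. This gives an $\ell^1$ Poincar\'e inequality with constant $C\kappa r$, which tensorizes because $w$ is a product. Hence
\[
\partial(A)\ge \frac c{\kappa r}\min\big(w(A),W-w(A)\big).
\]

Let $\phi_0=\Phi_0\ge e^{-d}m$, $h_i=\min(\phi_i,W-\phi_i)$ and $\phi_{i+1}=\phi_i+h_i/2$, and stop once $W-\phi_i\le e^{-d}m/2$. This takes at most $C\ln\kappa$ stages, and $h_i\ge e^{-d}m/2$ in each. While $|\Phi-\phi_i|\le h_i/2$ we have $\partial(A)\ge ch_i/(2\kappa r)$. By optional stopping, $\Phi$ passes from $\phi_i$ to $\phi_{i+1}$ within time $C\kappa r$, except with probability $2e^{-h_i/20}$. After the last stage it stays above $W-e^{-d}m$ forever, except with probability $e^{-cm}$. Since $w\ge e^{-d}$ on $B(\kappa r)$, the result follows.
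\end{proof}

\subsection{Entropy deficits}

Let $X$ be a random element of $G$ with law $\mu$. For a subgroup $H$ define the pointwise and mean \emph{deficits}
\[
\delta_H(x)=\log\frac{|H|\,\mu(x)}{\mu(Hx)},\qquad
D(H)=\E\,\delta_H(X)=\log|H|-\Ent(X\mid HX).
\]
If $h$ is uniform in $H$ and independent of $X$, then $D(H)=\Ent(hX)-\Ent(X)$, and this is also the relative entropy of $X$ with respect to $hX$. For $H'\le H$ we have $0\le D(H)-D(H')\le\log[H:H']$.

If $H$ normalizes a subgroup $\Gamma$, put $\delta_{H|\Gamma}=\delta_{H\Gamma}-\delta_\Gamma$ and $D(H\mid\Gamma)=D(H\Gamma)-D(\Gamma)$. The latter is the $H$-deficit of $uX$, with $u$ uniform in $\Gamma$. By the data processing inequality,
\begin{equation}\label{e:avg}
D(H\mid\Gamma)\le D(H\mid\Gamma')\quad\text{if $\Gamma'\le\Gamma$ and $H$ normalizes both.}
\end{equation}

Linear inequalities between mean deficits hold pointwise with high probability.

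\begin{lemma}\label{l:transfer}
Suppose that $\sum_ia_iD(H_i)\le b$ for every law on $G$. Then for every law and every $\beta>0$,
\[
\P\Big(\sum_ia_i\delta_{H_i}(X)>b+\beta\sum_i|a_i|\Big)\le q^{-\beta}.
\]
\end{lemma}

\begin{proof}
Suppose that the event, say $E$, has larger probability, and let $\nu=\mu(\cdot\mid E)$. On $E$ the pointwise $H$-deficit of $\nu$ is $\delta_H(x)+\log\frac{\mu(Hx)}{\mu(Hx\cap E)}$. By Jensen's inequality the $\nu$-mean of the last term lies between $0$ and $\log(1/\mu(E))<\beta$. So $\nu$ violates the hypothesis.
\end{proof}

\begin{lemma}\label{l:products}
\emph{(a)} If $H_1,\dots,H_k\le H$ and the product map $H_k\times\dots\times H_1\to H$ is injective, then
\[
D(H)\le\sum_iD(H_i)+\log\frac{|H|}{\prod_i|H_i|}.
\]
\emph{(b)} If $(P,U,Q)$ is a Heisenberg triple with all three dimensions at most $M$, then
\[
D(N(P,Q))\le\frac{12M}{\dim U}\Big(D(N(P,U^*))+D(N(U,Q))\Big)+4 .
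\]
\end{lemma}

\begin{proof}
Given subgroups $H_1,\dots,H_k$, let $x_0\sim\mu$, and successively sample $x_i=h_ix_{i-1}$ from $\mu$ conditioned on the coset $H_ix_{i-1}$. Every $x_i$ has law $\mu$, and
\[
\Ent(h_1,\dots,h_k\mid x_0)=\sum_i\log|H_i|-\Delta,\qquad \Delta=\sum_iD(H_i).
\]
In case (a) the left side equals $\Ent(x_k\mid x_0)$. This is at most $\Ent(x_k\mid Hx_k)=\log|H|-D(H)$, as claimed.

For (b), let $p=\lceil2M/\dim U\rceil$ and use the word
\[
(I+r_p)(I+r'_p)\cdots(I+r_1)(I+r'_1)(I+r_0),\qquad r_i\in P\otimes U^*,\quad r_i'\in U\otimes Q.
\]
It equals $I+\sum r_i+S_p+\sum_{i\ge1}r_iS_i$, where $S_i=r'_1+\dots+r'_i$. Let $H=N(P,U^*)N(P,Q)$. The coset $Hx_k$ is determined by $x_0$ and $r'=(r'_i)$. Given $r'$, the linear map $(r_i)\mapsto(\sum r_i,\sum r_iS_i)$ has an image of codimension $j\dim P$, where $j$ is the codimension in $Q$ of the span of the rows of $S_1,\dots,S_p$. Therefore
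\[
\log|H|-D(H)\ge\Ent(x_k\mid x_0,r')\ge\log|H|-M\,\E j-\Delta .
\]
If $r'$ were uniform we would have $\P(j\ge i)\le q^{iM-ip\dim U}\le q^{-iM}$, and hence $\E q^{Mj/2}\le q^2$. The actual law of $r'$ has relative entropy at most $\Delta$ with respect to the uniform law, so the entropy inequality gives $M\,\E j/2\le\Delta+2$. Thus $D(N(P,Q))\le D(H)\le3\Delta+4$. Finally, $p+1\le4M/\dim U$.
\end{proof}

\section{Growth of the entropy}

The aim of this section is the following.

\begin{proposition}\label{p:dense}
For every $\gamma>0$ there is $C=C(\gamma,d,q)$ such that, for some $T\le Cn$, we have $\mu_T\ge\nu$ for a measure $\nu$ with $\nu(G)\ge\frac12$ and $\nu(g)\le q^{\gamma n^2}/|G|$ for all $g$.
\end{proposition}

We first compare two consecutive scales. Let $B\subset B^+\subset\widetilde B\subset\Lambda$ have sizes $m,M,\widetilde M$. Call a random $Y\in G$ a \emph{$c$-scrambler} for these sets if:
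\begin{itemize}
\item $Y^{-1}V_B\subset V_{\widetilde B}$ and $V_B^*Y\subset V^*_{\widetilde B}$ almost surely;
\item for $b\in V_B$ and $z\in V_B^*$ uniform and independent of $Y$, the laws of $Y^{-1}b$ and $zY$ are those of uniform elements of $V_A$ and $V_A^*$, for a random set $A$ with $\P(|B^+\setminus A|>m)\le q^{-cm}$.
\end{itemize}

\begin{proposition}\label{p:gain}
Let $0<c\le1$ and $0<\gamma\le10^{-7}c^3$. There is $\epsilon=\epsilon(\gamma)>0$ such that the following holds for all large $m$. If $m\widetilde M\le\epsilon M^2$ and $\widetilde M\le m^2$, if $X$ is any random element of $G$, and if $Y$ is a $c$-scrambler independent of $X$, then
\[
\P\Big(\delta_{G_{B^+}}(X)>\gamma M^2,\ \ \delta_{Y^{-1}G_BY}(X)\le2\gamma m^2\Big)\le q^{-cm/500}.
\]
\end{proposition}

\begin{proof}
Put $a=\lfloor cm/100\rfloor$, and call an event \emph{likely} if it fails with probability at most $Cm^3q^{-a}$. Let $Y_0,Y_1$ be independent copies of $Y$. Let $H_i=Y_i^{-1}G_BY_i$, the group of the block $W_i=Y_i^{-1}V_B$, $W_i^*=V_B^*Y_i$. We show that the implication
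\begin{equation}\label{e:implication}
\delta_{H_0}(X),\ \delta_{H_1}(X)\le2\gamma m^2\quad\Longrightarrow\quad\delta_{G_{B^+}}(X)\le\gamma M^2
\end{equation}
is likely. The proposition then follows by conditioning on $X$ and applying the Cauchy--Schwarz inequality. We take $\epsilon\le\frac13$, so that $M\ge3m$.

\smallskip\noindent\emph{Step 1: the two blocks interact.}
Uniform elements of two subspaces whose pairing has rank $r$ are orthogonal with probability $\frac1q+(1-\frac1q)q^{-r}$. So if $r$ is the rank of the pairing of $W_1^*$ with $W_0$, and $A,A'$ are independent sets as in the definition of a scrambler, then
\[
\E q^{-r}=\E q^{-|A\cap A'|}\le q^{-m}+2q^{-cm}.
\]
It is therefore likely that $r\ge cm/2$, and likewise for $W_0^*$ and $W_1$. We assume this from now on.

\smallskip\noindent\emph{Step 2: marking.}
As a function of $Y_0$, choose $b_1,\dots,b_a\in W_0$ and $z_1,\dots,z_a\in W_0^*$ with $z_k(b_l)=1_{k=l}$. For $S\subset[a]$ let $b_S$ and $z_S$ be the corresponding spans, and let $S_k=S\cap[k-1]$. Let $\widetilde T\subset V_{\widetilde B}$ be the common kernel of the $z_k$, and let $\widetilde T^*\subset V^*_{\widetilde B}$ be the annihilator of the $b_k$. Put $T^+=\widetilde T\cap V_{B^+}$ and $T^{+*}=\widetilde T^*\cap V^*_{B^+}$.

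Build a set $S^+$ by examining $k=1,\dots,a$ in turn, and including $k$ if
\[
\delta_{N(T^+,z_k)\,|\,N(\widetilde T,z_{S^+_k})}(X)>2m .
\]
Then build $S^-$ by examining the indices outside $S^+$ in turn, and including $k$ if
\[
\delta_{N(b_k,T^{+*})\,|\,N(b_{S^-_k},\widetilde T^*)}(X)>2m .
\]

\smallskip\noindent\emph{Step 3: few indices are marked.}
We show that it is likely that the left side of \eqref{e:implication} forces $|S^+|,|S^-|\le a/4$. We treat $S^+$. All estimates below hold simultaneously for every subset of $[a]$, so the same argument, with vectors and row vectors exchanged, covers $S^-$.

By Step 1 there is a block $(U,U^*)$ of dimension $a$ with $U\subset W_0\cap\widetilde T$ and $U^*\subset W_1^*$. Let $P=W_1\cap\widetilde T\cap\ker U^*$, so that $\dim P\ge m-2a$. Then $(P,U,z_{[a]})$ is a Heisenberg triple, with $N(P,U^*)\le H_1$ and $N(U,z_{[a]})\le H_0$. For every law and every $S\subset[a]$, inequality \eqref{e:avg} and Lemma~\ref{l:products}(b) give
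\begin{align*}
\sum_{k\in S}D\big(N(P,z_k)\mid N(\widetilde T,z_{S_k})\big)
&\le\sum_{k\in S}D\big(N(P,z_k)\mid N(P,z_{S_k})\big)=D(N(P,z_S))\\
&\le\frac{12m}a\big(D(H_0)+D(H_1)\big)+4 .
\end{align*}
Apply Lemma~\ref{l:transfer} with $\beta=2a$, conditionally on $Y_0$ and $Y_1$, and take a union bound over $S$. It is likely that for all $S$,
\begin{equation}\label{e:columns}
\sum_{k\in S}\delta_{N(P,z_k)|N(\widetilde T,z_{S_k})}(X)\le\frac{12m}a\big(\delta_{H_0}(X)+\delta_{H_1}(X)\big)+6a^2 .
\end{equation}

Next we claim that it is likely that, for all $S$ and $k\notin S$, with $\Gamma=N(\widetilde T,z_S)$,
\begin{equation}\label{e:detect}
\delta_{N(T^+,z_k)|\Gamma}(X)>2m\quad\Longrightarrow\quad\delta_{N(P,z_k)|\Gamma}(X)\ge cm/2 .
\end{equation}
Fix $S$ and $k$. Condition on $Y_0$ and on the coset $N(\widetilde T,z_k)\Gamma X$. The $\Gamma$-cosets inside it are indexed by $\widetilde T$. Let $\xi\in\widetilde T$ be the index of $\Gamma X$ and let $w$ be its conditional law. Then $\xi$ is independent of $Y_1$, and for every subspace $P'\subset\widetilde T$,
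\[
\delta_{N(P',z_k)|\Gamma}(X)=\log\frac{|P'|\,w(\xi)}{w(\xi+P')} .
\]
Let $\mathcal S_i$ be the set of $v\in\widetilde T$ with $q^{-i-1}<w(v)\le q^{-i}$ and $|T^+|w(v)>q^{2m}w(v+T^+)$. We may ignore $i>\widetilde M+2a$, since these levels carry mass at most $q^{-2a}$.

Each coset of $T^+$ contains at most $|T^+|q^{1-2m}$ points of $\mathcal S_i$. So each coset of $V_{B^+}$ contains at most $q^{M+1-2m}$ of them. If $|B^+\setminus A|\le m$, a uniform element of $V_A$ therefore lies in $\mathcal S_i-\xi$ with probability at most $q^{1-m}$. Since $Y_1$ is a scrambler,
\[
\E\,|\mathcal S_i\cap(\xi+W_1)|\le q^m(q^{1-m}+q^{-cm})\le q^{m-cm+2}.
\]
Thus $|\mathcal S_i\cap(\xi+P)|\le q^{m-cm+2+2a}$ except with probability $q^{-2a}$. Also, summing over the cosets of $P$ with $Y_1$ fixed,
\[
\P\big(\xi\in\mathcal S_i,\ w(\xi+P)>q^{2a}\,w(\mathcal S_i\cap(\xi+P))\big)\le q^{-2a}.
\]
Outside these two events, $\xi\in\mathcal S_i$ implies $w(\xi+P)\le q^{m-cm+3+4a}w(\xi)$. The deficit along $P$ is then at least $cm-6a-3\ge cm/2$. A union bound over $i$, $S$ and $k$ proves the claim.

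Now take $S=S^+$ in \eqref{e:columns} and apply \eqref{e:detect} to each term. Under the left side of \eqref{e:implication} we get $|S^+|\,cm/2\le48\gamma m^3/a+6a^2$. As $\gamma\le10^{-7}c^3$, this gives $|S^+|\le a/4$.

\smallskip\noindent\emph{Step 4: the unmarked indices control $G_{B^+}$.}
For the moment let $S^+,S^-$ be any fixed disjoint subsets of $[a]$ of size at most $a/4$, and let $J$ be the complement of their union. Let $\Gamma$ be the block upper unitriangular group of the decomposition
\[
V_{\widetilde B}=b_{S^-}\oplus(b_J\oplus\widetilde T)\oplus b_{S^+}.
\]
It contains $N(\widetilde T,z_{S^+})$ and $N(b_{S^-},\widetilde T^*)$, and $\log|\Gamma|\le a\widetilde M$. Every subgroup that we now condition on $\Gamma$ acts only on the middle summand, and so normalizes $\Gamma$. By the chain rule and \eqref{e:avg},
\[
D\big(N(T^+,z_J)\mid\Gamma\big)+D\big(N(b_J,T^{+*})\mid\Gamma\big)\le\Sigma,
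\]
where
\[
\Sigma=\sum_{k\in J}\Big[D\big(N(T^+,z_k)\mid N(\widetilde T,z_{S^+_k})\big)+D\big(N(b_k,T^{+*})\mid N(b_{S^-_k},\widetilde T^*)\big)\Big].
\]

Choose a block $(T,T^*)$ inside $(T^+,T^{+*})$ of dimension at least $M-2a$. Split it into $s=\lceil4/\gamma\rceil$ blocks $(T_v,T_v^*)$ of nearly equal dimensions, and write $T_{<v}$ and $T_{>v}$ for the partial sums. Both $(T_{<v},b_J,T_v^*)$ and $(T_{>v},b_J,T_v^*)$ are Heisenberg triples, and $|J|\ge a/2$. Apply Lemma~\ref{l:products}(b) to $uX$, with $u$ uniform in $\Gamma$. It bounds each of $D(N(T_{<v},T_v^*)\mid\Gamma)$ and $D(N(T_{>v},T_v^*)\mid\Gamma)$ by $24M\Sigma/a+4$.

By uniqueness of the block $LU$ decomposition, these $2s$ groups multiply injectively into $\SL(T)$. The image has density at least $q^{-2M^2/s}$. Also $\SL(T)$ has index at most $q^{4aM+3}$ in $G_{B^+}$, and $D(\SL(T))\le D(\SL(T)\mid\Gamma)+\log|\Gamma|$. So Lemma~\ref{l:products}(a) gives, for every law,
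\[
D(G_{B^+})\le\frac{48sM}a\,\Sigma+\frac{2M^2}s+6a\widetilde M .
\]
Apply Lemma~\ref{l:transfer} with $\beta=3a$, and take a union bound over the at most $3^a$ pairs $(S^+,S^-)$. It is likely that this inequality holds pointwise for all pairs, with an additional error $600sMa$.

For the sets built in Step 2, each pointwise term in $\Sigma$ is at most $2m$. So whenever these sets have size at most $a/4$,
\[
\delta_{G_{B^+}}(X)\le\frac{2M^2}s+200\,s\,m\widetilde M\le\gamma M^2,
\]
provided that $\epsilon=\gamma/(400s)$. Together with Step 3 this proves \eqref{e:implication}.
\end{proof}

We now iterate from the whole grid down to a box of bounded size.

\begin{proof}[Proof of Proposition~\ref{p:dense}]
In this proof all laws, entropies and deficits are conditional on the clock rings, while $\P$ and $\E$ also average over the rings. Let $c_0=\min(1,c_1/(2\ln q))$, with $c_1$ from Proposition~\ref{p:voter}. We may assume that $\gamma\le10^{-7}c_0^3$. We choose a large constant $\kappa$, and then a large constant $R$.

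Let $r_j=\kappa^{j-J}L$ for $0\le j\le J$, where $J$ is such that $R\le r_0<\kappa R$. Put $\tau_j=C_1r_j\ln\kappa$ and $s_j=1+\tau_1+\dots+\tau_j$. We claim that for $t\ge s_J$,
\begin{equation}\label{e:production}
\P\big(\delta_G(X_{t-s_J})>\gamma n^2\big)\ge\tfrac12\quad\Longrightarrow\quad
\E\Ent(X_t)-\E\Ent(X_{t-1})\ge c'n,
\end{equation}
where $c'>0$ does not depend on $n$ or $t$.

This suffices. Since $\Ent(X_t)\le n^2$, the hypothesis of \eqref{e:production} fails at some time $T=t-s_J\le Cn$. Restrict the conditional law of $X_T$ to the set where $\delta_G\le\gamma n^2$, and average over the rings. The result is the required measure $\nu$.

To prove \eqref{e:production}, fix $x\in\Lambda$ and let $B_j=B(r_j)$ and $m_j=|B_j|$. Thus $B_J=\Lambda$. Put $\widetilde B_0=B_0$ and $\widetilde B_j=B(C_2\tau_j)$ for $j\ge1$, where $C_2$ is a large constant depending only on $d$. Then
\[
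m_{j-1}|\widetilde B_j|/m_j^2\le C\kappa^{-d}(\ln\kappa)^d .
\]
We fix $\kappa$ so that this is at most $\epsilon(\gamma)$. For large $R$ we also have $|\widetilde B_j|\le m_{j-1}^2$.

Let $\mathcal C_j$ be the smallest set of rings in $(t-s_j,t]$ with two properties: it contains all rings of that period on edges touching $\widetilde B_j$, and along with any ring it contains all later rings on edges sharing a vertex with it. These sets increase with $j$. Let $X^{(j)}$ be the ordered product of the gates up to time $t$ which are not in $\mathcal C_j$. Let $Y_j$ be the ordered product over $\mathcal C_j\setminus\mathcal C_{j-1}$, with $\mathcal C_{-1}=\emptyset$. Gates on disjoint edges commute, so
\[
X_t=Y_0X^{(0)},\qquad X^{(j-1)}=Y_jX^{(j)},\qquad X^{(J)}=X_{t-s_J}.
\]
Given the rings, $Y_j$ is independent of $X^{(j)}$.

Let $E_x$ be the following event. During $(t-1,t]$ no edge joining $B_0$ to its complement rings, and the edges inside $B_0$ ring in one fixed finite order, chosen so that the product of the gates has full support in $G_{B_0}$. Since $r_0$ is bounded, there is a constant $p>0$ such that $\P(E_x)\ge p$ and such that on $E_x$ the law of $Y_0$ dominates $p$ times the uniform law on $G_{B_0}$.

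Conditionally on $E_x$, and for each $j\ge1$, the rings satisfy the following, except with probability at most $C(\kappa)e^{-cr_{j-1}}$:
\begin{enumerate}
\item[(i)] $|\mathcal C_j\setminus\mathcal C_0|\le C\tau_j^{d+1}$;
\item[(ii)] $Y_j$ is a $c_0$-scrambler for $B_{j-1}\subset B_j\subset\widetilde B_j$.
\end{enumerate}
Indeed, consider self-avoiding paths of $k$ edges from a given vertex which ring in order during a period of length $s_j\le3\tau_j$. Their expected number is at most $(6d\tau_j)^k/k!$. So, outside the exceptional event, $\mathcal C_j$ stays within $B(2C_2\tau_j)$, which with a Poisson tail bound gives (i). For the same reason, no chain of rings going backwards from $B_{j-1}$ during $(t-s_j,t-s_{j-1}]$ leaves $\widetilde B_j$.

The gates of $Y_j$ after time $t-s_{j-1}$ do not touch $B_{j-1}$. Hence $Y_j$ acts on $V^*_{B_{j-1}}$, and $Y_j^{-1}$ acts on $V_{B_{j-1}}$, just as they would if $Y_j$ were the whole circuit of the period $(t-s_j,t-s_{j-1}]$. The random set in the definition of a scrambler is thus a biased voter model run for time $\tau_j$ along the reversed rings. Proposition~\ref{p:voter} and Markov's inequality give (ii). None of these estimates involves the rings constrained by $E_x$.

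Fix rings satisfying (i) and (ii). Write $m=m_{j-1}$ and $H=G_{B_{j-1}}$, and let $\mu,\mu'$ be the laws of $X^{(j)},X^{(j-1)}$. Let $\omega=3|\mathcal C_j\setminus\mathcal C_0|$. Every possible value $y$ of $Y_j$ has probability at least $q^{-\omega}$, so $\mu'(yg)\ge q^{-\omega}\mu(g)$. For each $y$, summing over cosets gives
\[
\E\,\frac{\mu'(HyX^{(j)})}{\mu(y^{-1}HyX^{(j)})}\le1 .
\]
So, except with probability $q^{-m}$,
\[
\delta_{Y_j^{-1}HY_j}(X^{(j)})\le\delta_H(X^{(j-1)})+\omega+m,
\]
where each deficit refers to the law of its argument. Now $\omega\le C(\kappa)r_{j-1}^{d+1}$ and $m^2\ge r_{j-1}^{2d}$. Since $d\ge2$, we have $\omega+m\le\gamma m^2$ once $R$ is large.

Put $p_j=\P\big(\delta_{G_{B_j}}(X^{(j)})>\gamma m_j^2\mid E_x\big)$. The last display and Proposition~\ref{p:gain} give
\[
p_j\le p_{j-1}+C(\kappa)e^{-cr_{j-1}}.
\]
For large $R$ the errors sum to at most $\frac14$. The event $E_x$ is independent of the past at time $t-s_J$, so the hypothesis of \eqref{e:production} says that $p_J\ge\frac12$. Hence $p_0\ge\frac14$.

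A pointwise deficit is below $-\beta$ with probability at most $q^{-\beta}$, so its negative part has mean at most $2$. Thus, given $E_x$, the $G_{B_0}$-deficit of $X^{(0)}$ has mean at least $\gamma m_0^2/4-2\ge1$. By concavity of entropy, on $E_x$ the mutual information
\[
I(Y_0;X_t)=\Ent(Y_0X^{(0)})-\Ent(X^{(0)})
\]
is at least $p$ times this deficit. Therefore $\E[1_{E_x}I(Y_0;X_t)]\ge p^2$.

Finally, choose a number of centres $x$, proportional to $n$, whose boxes $B_0$ are disjoint. The difference $\Ent(X_t)-\Ent(X_{t-1})$ is the mutual information between $X_t$ and the gates of $(t-1,t]$. Mutual information is superadditive over independent inputs, so this difference is at least the sum of $1_{E_x}I(Y_0;X_t)$ over the centres. This proves \eqref{e:production}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

It remains to remove a deficit of $\gamma n^2$ in time $O(n)$. We construct a component of the walk whose norm in every irreducible representation is a negative power of the dimension, up to a factor $q^{O(n)}$.

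A character $\chi$ of $N(P,Q)$ corresponds to a bilinear form on $P\times Q$, and the \emph{rank} of $\chi$ is the rank of this form. At most $q^{k(\dim P+\dim Q)}$ characters have rank at most $k$. Restricting to subspaces of $P$ and $Q$ does not increase the rank. In a unitary representation, let $\Pi_\chi$ project onto the $\chi$-isotypic subspace. Let $\Pi_{<k}(N)$ be the sum of the $\Pi_\chi$ over the characters of $N$ of rank less than $k$, and let $\Pi_{\ge k}(N)=I-\Pi_{<k}(N)$.

For a Heisenberg triple $(P,U,Q)$ with $\dim U=u$, and subspaces $P'\subset P$ and $Q'\subset Q$, define the group
\[
K(P',Q')=I+P'\otimes U^*+U\otimes Q'+P\otimes Q .
\]

\begin{lemma}\label{l:heis}
Let $\chi$ be a character of $N(P',Q')$ of rank $k$, and let $P'',Q''$ be the kernels of its bilinear form. Let $\theta$ be a complex measure on $K(P',Q')$ such that $|\theta|$ has total mass at most $1$ and gives mass at most $\alpha$ to each coset of $K(P'',Q'')$. Then $\|\rho(\theta)\Pi_\chi\|^2\le\alpha q^{uk}$ for every unitary $\rho$.
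\end{lemma}

\begin{proof}
Write $K'=K(P',Q')$ and $K''=K(P'',Q'')$, so that $[K':K'']=q^{2uk}$. The group $N(P',Q')$ is central in $K'$ and contains all its commutators. We may assume that $\rho$ is an irreducible representation of $K'$ in which $N(P',Q')$ acts by $\chi$.

An element $h$ lies in $K''$ exactly when $\chi([h,h'])=1$ for all $h'\in K'$. So the elements of $K''$ act as scalars, and all other elements have trace zero. It follows that $\dim\rho=q^{uk}$, and that distinct cosets of $K''$ give orthogonal operators in the Hilbert--Schmidt inner product. The squared Hilbert--Schmidt norm of $\rho(\theta)$ is therefore at most $\alpha q^{uk}$.
\end{proof}

Split the coordinates as $V=V_1\oplus V_2\oplus V_3$, where $\dim V_2=u=\lceil n/1000\rceil$ and the other two dimensions differ by at most one. Let $T$ and $\nu$ be given by Proposition~\ref{p:dense} with $\gamma=10^{-7}$.

\begin{proposition}\label{p:pieces}
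The measure $4\mu_T$ dominates a mixture of probability measures, called pieces, with the following property. Each piece has subspaces $P'\subset V_1$ and $Q'\subset V_3^*$, of codimension at most $n/2000$, such that if $X$ is drawn from the piece then
\begin{equation}\label{e:piece}
\big\|\E[\varphi(X)\rho(X)]\,\Pi_{\ge k}(N(P',Q'))\big\|\le q^{-nk/4000}
\end{equation}
for every unitary $\rho$, every $k\ge1$ and every function $\varphi$ with $|\varphi|\le1$.
\end{proposition}

\begin{proof}
Use the triple $(V_1,V_2,V_3^*)$ and let $K=K(V_1,V_3^*)$. Among all cosets $gK'$, with $K'=K(P',Q')$, choose one which maximizes $\nu(gK')|K'|^{-3/4}$. The normalized restriction of $\nu$ to this coset is a piece. Remove it from $\nu$, and repeat as long as the remaining mass is at least $\frac14$. In total we remove mass at least $\frac14$.

At each step some coset of $K$ has mass at least $|K|/(4|G|)$, while $\nu(gK')\le q^{\gamma n^2}|K'|/|G|$. Maximality gives $[K:K']\le(4q^{\gamma n^2})^4\le q^{5\gamma n^2}$. The two codimensions therefore sum to at most $5\gamma n^2/u\le n/2000$.

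Maximality also shows that the piece gives mass at most $[K':K'']^{-3/4}$ to each coset of any $K''=K(P'',Q'')\le K'$. For a character of rank $k'$, Lemma~\ref{l:heis} thus applies with $\alpha=q^{-3uk'/2}$ and gives the bound $q^{-uk'/4}$. The projections $\Pi_\chi$ are mutually orthogonal and commute with $\rho(K')$, so \eqref{e:piece} follows.
\end{proof}

Call these \emph{right pieces}. Exchanging $V_1$ with $V_3$ and taking inverses gives a decomposition into \emph{left pieces}. A left piece has subspaces $P'\subset V_3$ and $Q'\subset V_1^*$, and satisfies \eqref{e:piece} with the projection on the left.

Let $m$ be the largest multiple of $3$ below $0.497n$. Given a right piece with subspaces $(P^+,Q^+)$ and a left piece with subspaces $(P^-,Q^-)$, choose blocks of dimension $m$,
\[
(W_1,W_1^*)\subset(P^+,Q^-),\qquad(W_3,W_3^*)\subset(P^-,Q^+).
\]
Put
\begin{equation}\label{e:junction}
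N^+=N(W_1,W_3^*),\qquad N^-=N(W_3,W_1^*),\qquad H=\SL(W_1\oplus W_3).
\end{equation}
Since $N^\pm\le N(P^\pm,Q^\pm)$, the bound \eqref{e:piece} holds with $N^+$ for the right piece and with $N^-$ for the left piece. The block of $H$ has codimension $e=n-2m\le n/100$.

\begin{proposition}\label{p:opposite}
For every unitary $\rho$ and every $k\ge1$ there is a complex measure $\theta$ on $H$, with $|\theta(h)|\le q^{C_3nk}/|H|$, such that
\[
\big\|\Pi_{<k}(N^+)\Pi_{<k}(N^-)-\rho(\theta)\big\|\le q^{-nk}.
\]
Here $C_3$ is an absolute constant.
\end{proposition}

\begin{proof}
Write $\Pi^\pm=\Pi_{<k}(N^\pm)$. The group $\SL(W_1)$ normalizes $N^\pm$ and preserves ranks, so it commutes with $\Pi^\pm$. Split $W_1$ into three blocks $U_1,U_2,U_3$ of dimension $l=m/3\ge n/7$, and let $U$ be a block of dimension $l$ inside $W_3$. Then $(U_1,U,U_2^*)$ is a Heisenberg triple, with $R^+=N(U_1,U^*)\le N^+$ and $R^-=N(U,U_2^*)\le N^-$.

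Let $\chi$ be a character of $N(U_1,U_2^*)$ of rank $k'$, and let $\psi^\pm$ be characters of $R^\pm$. The operator $\Pi_{\psi^+}\Pi_{\psi^-}$ comes from a measure whose absolute value is uniform modulo the corner. Lemma~\ref{l:heis} with $\alpha=q^{-2lk'}$ gives $\|\Pi_{\psi^+}\Pi_\chi\Pi_{\psi^-}\|\le q^{-lk'/2}$. Each of $\Pi^\pm$ is a sum of at most $q^{nk}$ isotypic projections, and each of these is dominated by one for $R^\pm$. Hence, for $k'\ge60k$,
\begin{equation}\label{e:uncertainty}
\|\Pi^+\Pi^-\Pi_\chi\|=\|\Pi^+\Pi_\chi\Pi^-\|\le q^{2nk-lk'/2}\le q^{-2nk}.
\end{equation}

Call an irreducible representation $\sigma$ of $\SL(W_1)$ \emph{low} if its restriction to $N(U_1,U_2^*)$ contains only characters of rank less than $60k$. Let $\Pi_1$ be the sum of the isotypic projections of the low representations. On the $\sigma$-isotypic component, $\Pi^+\Pi^-$ acts only on the multiplicity space. If $\sigma$ is not low, its norm there is bounded by \eqref{e:uncertainty}. So $\|\Pi^+\Pi^-(I-\Pi_1)\|\le q^{-2nk}$.

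Low representations have small dimension. To see this, recall that $\SL(W_1)$ is a product of a bounded number of the six conjugate groups $N(U_i,U_j^*)$, taken in a fixed order. Indeed, boundedly many block row operations reduce any element to $\mathrm{diag}(g,I,I)$. By Thompson's theorem~\cite{Th}, $g=[x,y]$ with $x,y\in\mathrm{GL}_l(q)$. Then $\mathrm{diag}(g,I,I)$ is the commutator of $\mathrm{diag}(x,x^{-1},I)$ and $\mathrm{diag}(y,I,y^{-1})$, and each of these is a product of six block elementary matrices.

If $\sigma$ is low, the image of each $N(U_i,U_j^*)$ spans a space of operators of dimension at most $q^{120lk}$. The image of $\SL(W_1)$ spans all operators, by Burnside's theorem, so $(\dim\sigma)^2\le q^{Cnk}$. The group $\SL_m(q)$ has at most $2.5\,q^{m-1}$ irreducible representations~\cite{FG}. Hence $\Pi_1$ comes from a measure on $\SL(W_1)$ whose density is bounded by $\sum_{\sigma\text{ low}}(\dim\sigma)^2\le q^{Cnk}$.

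Define $\Pi_3$ for $\SL(W_3)$ in the same way, exchanging $N^+$ and $N^-$. Then $\Pi^+\Pi^-$ is within $2q^{-2nk}$ of $\Pi^+\Pi_1\Pi_3\Pi^-$. The four factors come from measures with densities at most $q^{Cnk}$ on $N^+$, $\SL(W_1)$, $\SL(W_3)$ and $N^-$. These four groups multiply injectively into $H$, and the image has density at least $q^{-6}$. This gives $\theta$.
\end{proof}

We next combine three such groups. For $i=1,2,3$ let $H_i$ be the group of a block of codimension $e$. It is the pointwise stabilizer in $G$ of a subspace $F_i\subset V$ and a subspace $Z_i\subset V^*$, both of dimension $e$. Say that the three groups are in \emph{general position} if $F_i\cap F_2=0$ and $Z_i\cap Z_2=0$ for $i=1,3$.

\begin{proposition}\label{p:three}
Suppose that $H_1,H_2,H_3$ are in general position, and let $h_i\in H_i$ be independent and uniform. For each $j\ge1$ there is an event $\mathcal G_j$ with $\P(\mathcal G_j^c)\le q^{-nj/2}$ and
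\[
\P(h_1h_2h_3=g,\ \mathcal G_j)\le q^{C_4nj}/|G|\qquad\text{for all }g\in G .
\]
Here $C_4$ is an absolute constant.
\end{proposition}

\begin{proof}
For $j>e$ take the whole space and use $[G:H_3]\le q^{2ne+3}$. So let $j\le e$. Let $(W,W^*)$ be the block of $H_2$. For $i=1,3$ let $F_i'$ and $Z_i'$ be the projections of $F_i$ and $Z_i$ to $W$ and $W^*$, along $F_2$ and $Z_2$. They have dimension $e$. Let $\mathcal G_j$ be the event that both $h_2F_3'\cap F_1'$ and $Z_3'h_2^{-1}\cap Z_1'$ have dimension less than $j$. A union bound over $j$-dimensional subspaces gives $\P(\mathcal G_j^c)\le2q^{j(3e-n)}\le q^{-nj/2}$.

Suppose that $h_1h_2h_3=g$. Then $z(h_2f)=z(gf)$ for $z\in Z_1$, $f\in F_3$, and $z(h_2^{-1}f)=z(g^{-1}f)$ for $z\in Z_3$, $f\in F_1$. So $g$ prescribes the pairing of $Z_1'$ with $h_2F_3'$, and that of $Z_3'$ with $h_2^{-1}F_1'$. Reveal $h_2$ on a basis of $F_3'$. Then reveal $h_2^{-1}$ on $e-j$ vectors of $F_1'$ which are independent modulo $h_2F_3'$; these exist on $\mathcal G_j$. Each revealed vector is uniform in $W$ outside a subspace of dimension at most $2e$, and so has the prescribed pairings with conditional probability at most $2q^{-e}$. Thus the probability that $\mathcal G_j$ holds and all the pairings are as prescribed is at most $(2q^{-e})^{2e-j}$.

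Given $h_2$, there are at most $|H_1\cap h_2H_3h_2^{-1}|$ pairs $(h_1,h_3)$ with $h_1h_2h_3=g$. This group fixes $F_1+h_2F_3$ and $Z_1+Z_3h_2^{-1}$ pointwise. On $\mathcal G_j$ both spaces have dimension at least $2e-j$, so the group has order at most $q^{(n-2e+j)^2}$. As $|H_i|\ge q^{(n-e)^2-3}$, the probability in question is at most
\[
(2q^{-e})^{2e-j}\,q^{(n-2e+j)^2-2(n-e)^2+6}\le q^{-n^2+C_4nj}.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:power}
Let $T'=6T+2t_0$. There are constants $p,c>0$ and a probability measure $\nu_*$ such that $\mu_{T'}\ge p\nu_*$ and
\[
\|\rho(\nu_*)\|\le q^{2n}(\dim\rho)^{-c}
\]
for every irreducible representation $\rho$ of $G$.
\end{proposition}

\begin{proof}
Consider a product of independent elements
\[
\Xi=\xi_1\xi_2\,Y\,\xi_3\xi_4\,Y'\,\xi_5\xi_6 .
\]
Here $Y$ and $Y'$ have law $\mu_{t_0}$, the elements $\xi_1,\xi_3,\xi_5$ are drawn from fixed right pieces, and $\xi_2,\xi_4,\xi_6$ are drawn from fixed left pieces. The pieces of $\xi_{2i-1}$ and $\xi_{2i}$ determine groups $N_i^\pm$ and $H_i$ as in \eqref{e:junction}. Put $g=\xi_2Y\xi_3$ and $g'=\xi_4Y'\xi_5$. Let $\mathcal G$ be the event that $g^{-1}H_1g$, $H_2$ and $g'H_3g'^{-1}$ are in general position. Conditioning on the $\xi_i$ and using \eqref{e:generic} shows that $\P(\mathcal G)\ge\frac12$.

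Fix $k\ge1$. In $\E[1_{\mathcal G}\rho(\Xi)]$ insert, one at a time, the projection $\Pi_{<k}(N_i^+)$ to the right of $\rho(\xi_{2i-1})$ and the projection $\Pi_{<k}(N_i^-)$ to the left of $\rho(\xi_{2i})$, for $i=1,2,3$. Each insertion changes the operator by at most $q^{-nk/4000}$. To see this, condition on every factor except the adjacent $\xi$, and apply \eqref{e:piece} with $\varphi=1_{\mathcal G}$; everything else in the product is then a fixed contraction.

Now fix all eight factors, within $\mathcal G$. By Proposition~\ref{p:opposite} the resulting operator is within $Cq^{-nk}$ of
\[
\rho(\xi_1)\,\rho(\theta_1)\rho(g)\rho(\theta_2)\rho(g')\rho(\theta_3)\,\rho(\xi_6).
\]
Up to unitary factors on either side, this is $\E[\Theta\,\rho(h_1h_2h_3)]$. Here the $h_i$ are independent and uniform in three groups in general position, and $\Theta$ is a function of the $h_i$ with $|\Theta|\le q^{3C_3nk}$.

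Split this expectation according to $\mathcal G_j$, with $j=\lceil(6C_3+2)k\rceil$. The part on $\mathcal G_j^c$ has norm at most $q^{-nk}$. The part on $\mathcal G_j$ comes from a measure bounded pointwise by $q^{C_5nk}/|G|$, for an absolute constant $C_5\ge1$. By Plancherel's formula its norm is at most $q^{C_5nk}(\dim\rho)^{-1/2}$. Altogether,
\[
\big\|\E[1_{\mathcal G}\rho(\Xi)]\big\|\le Cq^{-nk/4000}+q^{C_5nk}(\dim\rho)^{-1/2}.
\]
Take $k=\lfloor\log(\dim\rho)/(4C_5n)\rfloor$ and $c=1/(16000C_5)$. If $k\ge1$, the right side is at most $Cq^n(\dim\rho)^{-c}$. If $k=0$, the same bound holds because the left side is at most $1$.

Finally, average the law of $\Xi$ restricted to $\mathcal G$ over the six pieces, multiply by $4^{-6}$, and use Proposition~\ref{p:pieces}. We obtain a measure dominated by $\mu_{T'}$, of mass at least $4^{-6}/2$. Its normalization is $\nu_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
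Fix $\epsilon>0$ and let $r=\lceil1/c\rceil$, with $c$ from Proposition~\ref{p:power}. Write $\mu_{T'}=p\nu_*+(1-p)\nu'$ and expand $\mu_{kT'}$ as a mixture of words in $\nu_*$ and $\nu'$. For a large constant $k=k(\epsilon)$, the words with fewer than $r$ factors $\nu_*$ have total weight at most $\epsilon/2$.

Let $w$ be any other word and let $\pi$ be the uniform law. Plancherel's formula and Propositions~\ref{p:gap} and~\ref{p:power} give
\[
4\|w*\mu_t-\pi\|_{\mathrm{TV}}^2\le\sum_{\rho\ne1}(\dim\rho)^2\,q^{4nr}(\dim\rho)^{-2cr}e^{-2\lambda t}\le2.5\,q^{n+4nr}e^{-2\lambda t},
\]
where we again used the bound of~\cite{FG} on the number of irreducible representations. For $t=Cn$ with $C$ large this tends to zero. So $\mu_{kT'+t}$ is within $\epsilon$ of $\pi$, and $kT'+t\le C(\epsilon)n$. This proves the upper bound.

For the lower bound, arrange a circuit with at most $k$ gates in layers, placing each gate just above the highest earlier gate with which it shares a vertex. The first layer is one of at most $2^{dn}$ sets of edges. If a layer has $k_i$ gates, then the next one is a subset of the at most $4dk_i$ edges touching it. Each gate takes at most $q^3$ values. Hence
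\begin{equation}\label{e:count}
|\{g:\ell(g)\le k\}|\le2^{dn+4dk+1}q^{3k}.
\end{equation}
For $k=cn^2$ with $c$ small, this is $o(|G|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:complexity}]
By \eqref{e:count}, we have $\E\,\ell(g_s)\ge cn^2$ for all $s\ge\tmix$. Let $t\ge1$ and $k=\lceil\tmix/t\rceil$. The element $g_{kt}$ is a product of $k$ copies of $g_t$, and $\ell$ is subadditive. So $k\,\E\,\ell(g_t)\ge cn^2$. Since $\tmix\le Cn^2$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaH} T. Baer and J. Haah, \emph{Random unitary circuits with constant spectral gap}, arXiv:2607.20919.

\bibitem{BH} A. Ben-Hamou, \emph{Mixing time of a matrix random walk generated by elementary transvections}, Electron. Commun. Probab. \textbf{30} (2025).

\bibitem{BHO} A. Ben-Hamou and S. Overgaard, \emph{Mixing time of the transvection walk on $\SL_n(\mathbb Z_p)$}, arXiv:2610.25449.

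\bibitem{BG} M. Bramson and D. Griffeath, \emph{On the Williams--Bjerknes tumour growth model I}, Ann. Probab. \textbf{9} (1981), 173--185.

\bibitem{BJN} M. Braverman, A. Jain and S. Newman, \emph{Optimal marginal mixing for transvection-based trapdoored matrices over large fields}, arXiv:2611.05573.

\bibitem{CHH} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan, \emph{Incompressibility and spectral gaps of random circuits}, arXiv:2406.07478.

\bibitem{CP} D. Coppersmith and I. Pak, \emph{Random walk on upper triangular matrices mixes rapidly}, Probab. Theory Related Fields \textbf{117} (2000), 407--417.

\bibitem{DS} P. Diaconis and L. Saloff-Coste, \emph{Walks on generating sets of abelian groups}, Probab. Theory Related Fields \textbf{105} (1996), 393--421.

\bibitem{EKL} S. Evra, G. Kindler and N. Lifshitz, \emph{Polynomial Bogolyubov for special linear groups via tensor rank}, arXiv:2404.00641.

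\bibitem{FG} J. Fulman and R. Guralnick, \emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements}, Trans. Amer. Math. Soc. \textbf{364} (2012), 3023--3070.

\bibitem{GM} S. Ganguly and F. Martinelli, \emph{Upper triangular matrix walk: cutoff for finitely many columns}, arXiv:1612.08741.

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, \emph{Query-to-communication lifting for BPP}, SIAM J. Comput. \textbf{49} (2020).

\bibitem{GH} S. Gurevich and R. Howe, \emph{Harmonic analysis on $\mathrm{GL}_n$ over finite fields}, arXiv:2105.12369.

\bibitem{K1} M. Kassabov, \emph{Kazhdan constants for $\SL_n(\mathbb Z)$}, Internat. J. Algebra Comput. \textbf{15} (2005), 971--995.

\bibitem{K2} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. \textbf{170} (2007), 297--326.

\bibitem{LPW} D. A. Levin, Y. Peres and E. L. Wilmer, \emph{Markov chains and mixing times}, Amer. Math. Soc., 2009.

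\bibitem{NVH} A. Nahum, S. Vijay and J. Haah, \emph{Operator spreading in random unitary circuits}, Phys. Rev. X \textbf{8} (2018), 021014.

\bibitem{NS} E. Nestoridi and A. Sly, \emph{The random walk on upper triangular matrices over $\mathbb Z/m\mathbb Z$}, arXiv:2012.08731.

\bibitem{PS} Y. Peres and A. Sly, \emph{Mixing of the upper triangular matrix walk}, arXiv:1105.4402.

\bibitem{PiS} N. Pillai and A. Smith, \emph{Mixing on $k$ columns of the transvection walk}, arXiv:2605.27212.

\bibitem{Stong} R. Stong, \emph{Random walks on the groups of upper triangular matrices}, Ann. Probab. \textbf{23} (1995), 1939--1949.

\bibitem{Th} R. C. Thompson, \emph{Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. \textbf{101} (1961), 16--33.

\bibitem{VSS} N. A. Vavilov, A. V. Smolensky and B. Sury, \emph{Unitriangular factorizations of Chevalley groups}, J. Math. Sci. \textbf{183} (2012), 584--599.

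\end{thebibliography}
\end{document}
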